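\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,esint}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\ep{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{corol}[teo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[$H^2$ regularity for elliptic parametric integrals]
{$H^2$ regularity for the Plateau problem of elliptic parametric integrals in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove interior $H^2$ and $C^{1,\alpha}$ regularity for continuous, conformally parametrized weak extremals of $\int F(X,\partial_1X\wedge\partial_2X)$ in $\R^3$, for every elliptic integrand $F$ of class $C^2$. No dominance function, symmetry or closeness to the area integrand is required. When $F$ is of class $C^3$, we show that the solutions of the Plateau problem have no interior branch points.
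\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be the unit disc of $\R^2=\C$ and let $\Gamma\subset\R^3$ be an oriented rectifiable Jordan curve. The subject of this paper is the interior regularity of the solutions of the Plateau problem
\begin{equation}\label{problem}
\text{minimize}\quad \F(X)=\int_BF(X,\partial_1X\wedge\partial_2X)\quad\text{among }X\in\mathcal C(\Gamma).
\end{equation}
Here $\mathcal C(\Gamma)$ consists of the maps in $H^1(B,\R^3)$ whose trace is a continuous, weakly monotone, orientation preserving parametrization of $\Gamma$. The integrand $F\colon\R^3\times\R^3\to\R$ always satisfies
\begin{enumerate}
\item[(F1)] $F(x,tZ)=tF(x,Z)$ for $t\ge0$, and $m_1|Z|\le F(x,Z)\le m_2|Z|$ with $m_1>0$;
\item[(F2)] $F$ is of class $C^2$ for $Z\ne0$, and $F_{ZZ}(x,Z)$ is positive definite on $Z^\perp$.
\end{enumerate}
Since $\F$ is invariant under changes of parameters, a parametrization has to be fixed. We call $X$ \emph{conformal} if $|\partial_1X|=|\partial_2X|$ and $\partial_1X\cdot\partial_2X=0$ a.e. A \emph{solution} of \eqref{problem} is a conformal minimizer.

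\medskip

The choice $F=|Z|$ gives minimal surfaces, and $F=|Z|+Q(x)\cdot Z$ gives surfaces of prescribed mean curvature. General integrals of this form, known as Cartan functionals, describe anisotropic surface energies and areas in Finsler spaces, see \cite{J,OvM}.

In the two classical cases a conformal extremal solves a semilinear system, and minimizers are immersions by the work of Osserman, Gulliver and Alt \cite{O,G,Alt,GOR}. For general $F$ the principal part of the Euler system depends on the unit normal, which is a priori only measurable.

\medskip

The existence theory goes back to Sigalov, Cesari, Danskin and Morrey, see \cite[Chapter 9]{Mo}. The results closest to ours are those of Hildebrandt and von der Mosel \cite{HM1,HM2}, who show, in any codimension, that
\begin{itemize}
\item problem \eqref{problem} has a solution;
\item every solution is continuous in $\overline B$ and H\"older continuous in $B$;
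\item if $F$ has a \emph{perfect dominance function}, every solution is in $H^2_{loc}(B)\cap C^{1,\alpha}(B)$ for some $\alpha>0$.
\end{itemize}
A perfect dominance function is, roughly, a $2$-homogeneous Lagrangian $G(x,p)$, regular and elliptic for $p\ne0$, which majorizes $F(x,p_1\wedge p_2)$ and agrees with it exactly on conformal matrices. One is known to exist for $F=k|Z|+F^*$ with $k$ large in terms of $F^*$ \cite{HM3}. The higher regularity of Finsler minimal surfaces in \cite{OvM} rests on a restriction of the same kind. To our knowledge, it has remained open whether the solutions of \eqref{problem} are $C^1$ under (F1) and (F2) alone, and whether they are immersions, even when $F$ is smooth and independent of $x$.

Other approaches give smooth surfaces for different problems. Minimizing currents in $\R^3$ are regular in the interior \cite{SSA}, but their genus is not prescribed. White \cite{Wh} finds smooth discs which minimize among embedded discs, when $F$ is even in $Z$ and $\Gamma$ lies on the boundary of a convex set. The metric theory of \cite{LW} gives H\"older continuity. Polyconvexity alone does not suffice for everywhere regularity either, even in two dimensions \cite{GuT}.

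\medskip

We answer both questions. The starting point is the method by which Del Pezzo and Mart\'inez \cite{DM} obtain $H^2$ bounds for the planar $p(x)$-Laplacian. One writes the equation in nondivergence form and retains only the ellipticity of the coefficients. In two variables the square of the Hessian is then bounded by minus its determinant plus lower order terms (Lemma \ref{bern}, an inequality going back to Bernstein), and the determinant is a divergence.

We use this twice. When $F$ does not depend on $x$, a linear combination of the conservation laws turns any weak extremal into a branched solution of one uniformly elliptic scalar equation, and the inequality shows that the normal is quasiregular. A blow-up argument then gives $C^1$ regularity for general $F$. Next we apply the inequality to the second fundamental form. Its determinant is a divergence by the Gauss equation, and this controls the curvature across the set where $\nabla X=0$.

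\medskip

The first theorem does not need minimality. We say that $X$ is a \emph{weak extremal} if $\frac{d}{dt}\F(X+t\varphi)|_{t=0}=0$ for all $\varphi\in C_0^\infty(B,\R^3)$.

\begin{teo}\label{main}
Let $F$ satisfy {\rm(F1)} and {\rm(F2)}, and let $X\in H^1(B,\R^3)$ be a continuous conformal weak extremal. Then $X\in H^2_{loc}(B)$. In fact $X\in W^{2,s}_{loc}(B)\cap C^{1,\alpha}_{loc}(B)$ for all $s<\infty$ and $\alpha<1$. If $X$ is not constant, then
\begin{enumerate}
\item for each $z_0\in B$ there are $m\ge1$ and $A\in\C^3\setminus\{0\}$ such that
\[
X_z=A(z-z_0)^{m-1}+o(|z-z_0|^{m-1}),
\]
so the branch points (the zeros of $\nabla X$) are isolated;
\item the unit normal extends to a locally H\"older continuous map in $H^1_{loc}(B,S^2)$.
\end{enumerate}
\end{teo}

\begin{teo}\label{imm}
Assume in addition that $F$ is of class $C^3$ for $Z\neq0$. Then every solution of \eqref{problem} is a $C^2$ immersion in $B$ and maps $\partial B$ homeomorphically onto $\Gamma$. It is $C^\infty$ in $B$ if $F$ is $C^\infty$ for $Z\ne0$.
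\end{teo}

Together with the existence theorem quoted above, this gives

\begin{corol}
If $F$ satisfies {\rm(F1)} and {\rm(F2)} and is smooth for $Z\ne0$, then every oriented rectifiable Jordan curve in $\R^3$ bounds a disc which minimizes $\F$ and is smoothly immersed in the interior.
\end{corol}

Thus the theorems of Douglas, Rad\'o, Osserman, Gulliver and Alt hold for all smooth elliptic integrands in $\R^3$.

\bigskip

\noindent{\bf Organization of the paper}. Section \ref{prel} fixes the notation and lists the tools. Section \ref{auto} deals with integrands independent of $x$. Theorem \ref{main} is proved in Section \ref{pmain} and Theorem \ref{imm} in Section \ref{minim}. Section \ref{comm} discusses the scope of the results. Appendix \ref{appA} contains three lemmas on linear equations, and Appendix \ref{appB} a cut and paste construction.

\section{Preliminaries}\label{prel}

Components of vectors carry upper indices. A $3\times2$ matrix $p$ has columns $p_1,p_2$, and $\langle p,q\rangle=p_1\cdot q_1+p_2\cdot q_2$. Let $\K$ be the cone of conformal matrices. For $p\in\K\setminus\{0\}$ we write $p_1\wedge p_2=\frac12|p|^2N(p)$, with $N(p)\in S^2$. We set
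\[
\chi(x,N)=F_Z(x,N),
\]
and omit $x$ when it is fixed. The point $x$ always stays in a compact set, on which the positive constants $c,C$ may depend. We write $f\simeq g$ if $cg\le f\le Cg$. Note that $F_{ZZ}(x,Z)Z=0$.

\begin{lema}\label{conv}
For $N,\tilde N\in S^2$,
\[
|\chi(N)-\chi(\tilde N)|\le C|N-\tilde N|,\qquad (\chi(N)-\chi(\tilde N))\cdot N\simeq|N-\tilde N|^2 .
\]
\end{lema}

\begin{proof}
The first bound is clear. Let $n(s)$, $0\le s\le\phi\le\pi$, be a unit speed geodesic from $N$ to $\tilde N$. Since $N=n\cos s-\dot n\sin s$,
\[
(\chi(N)-\chi(\tilde N))\cdot N=\int_0^\phi\sin s\;F_{ZZ}(n)\dot n\cdot\dot n\,ds\simeq1-\cos\phi=\tfrac12|N-\tilde N|^2.\qedhere
\]
\end{proof}

For $b\in\R^3$ and $p_1\wedge p_2\ne0$ put
\[
a_b(x,p)=\big(p_2\wedge(\chi-b),\,(\chi-b)\wedge p_1\big),\qquad \chi=F_Z(x,p_1\wedge p_2),
\]
and put $a_b(x,0)=0$. Then
\begin{equation}\label{pair}
\langle a_b(x,p),q\rangle=(\chi-b)\cdot(q_1\wedge p_2+p_1\wedge q_2).
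\end{equation}
The map $a_b$ is $C^1$, and $1$-homogeneous in $p$, on an open cone containing $\K\setminus\{0\}$. Hence, for bounded $b$,
\begin{equation}\label{lip}
|a_b(x,p)-a_b(\tilde x,\tilde p)|\le C|p-\tilde p|+C|x-\tilde x||p|\qquad(p,\tilde p\in\K).
\end{equation}

Let $X$ be continuous and conformal. Where $\partial_1X\wedge\partial_2X=0$ we have $\nabla X=0$, so there the integrand of $\F(X+t\varphi)$ is $O(t^2)$. By dominated convergence the first variation exists. Thus solutions of \eqref{problem} are weak extremals, and $X$ is a weak extremal if and only if
\begin{equation}\label{EL}
\dv a_b(X,\nabla X)=F_x(X,\partial_1X\wedge\partial_2X).
\end{equation}
The constant vector $b$ is arbitrary, because $(\partial_2X\wedge b,\,b\wedge\partial_1X)$ is divergence free. The right hand side is bounded by $C|\nabla X|^2$, and bounded $H^1$ test functions with compact support are admissible.

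With $N=N(\nabla X)$, conformality gives $\partial_1X=\partial_2X\wedge N$ and $\partial_2X=N\wedge\partial_1X$. So, for any constant $N_0$,
\begin{equation}\label{lap1}
\Delta X=\partial_1\big(\partial_2X\wedge(N-N_0)\big)+\partial_2\big((N-N_0)\wedge\partial_1X\big).
\end{equation}
If $N\in H^1$, this becomes
\begin{equation}\label{lap2}
\Delta X=\partial_2X\wedge\partial_1N+\partial_2N\wedge\partial_1X .
\end{equation}

\medskip

A map $f\in H^1_{loc}(\Omega,\C)$, $\Omega\subset\C$, is \emph{quasiregular} if $|Df|^2\le K\det Df$ a.e.\ for some $K$. It is \emph{quasiconformal} if it is also a homeomorphism. The following facts can be found in \cite{AIM}.

\begin{teo}\label{qr}
Quasiconformal maps and their inverses are locally H\"older continuous and preserve null sets. Composition with them preserves $H^1_{loc}$, and the chain rule holds. Every quasiregular map has the form $H\circ\Theta$, with $\Theta\colon\C\to\C$ quasiconformal and $H$ holomorphic in $\Theta(\Omega)$. It satisfies $\sup_{B_{r/2}}|f|^2\le C(K)\fint_{B_r}|f|^2$ on discs $B_r\subset\Omega$.
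\end{teo}

In particular, a nonconstant quasiregular map has $\det Df>0$ a.e. Near each point $z_0$ it has the form $f(z_0)+\zeta^m$ with $\zeta$ quasiconformal, and $m=1$ outside a discrete set.

We shall use the Gehring lemma, the criteria of Morrey and Campanato, and the next case of the Schauder estimates, see \cite{Gi}. For scalar equations we refer to \cite{GT}.

\begin{teo}\label{sch}
Let $V\in H^1(B,\R^n)$ solve $\Delta V=\dv(L\nabla V)$, where the linear maps $L(z)$ have norm at most $1/2$ and are of class $C^\alpha$ in $z$. Then $\|V\|_{C^{1,\alpha}(B_{1/2})}\le C\|V\|_{L^2(B)}$, with $C$ depending on $n$, $\alpha$ and $\|L\|_{C^\alpha}$.
\end{teo}

The last tool is the isoperimetric inequality of Wente \cite{We}.

\begin{teo}\label{wente}
Let $V,W\in H^1\cap L^\infty(B,\R^3)$ have the same trace. Then
\[
\Big|\int_BV\cdot(\partial_1V\wedge\partial_2V)-\int_BW\cdot(\partial_1W\wedge\partial_2W)\Big|
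\le C\Big(\int_B|\nabla V|^2+|\nabla W|^2\Big)^{3/2}
\]
with an absolute constant $C$.
\end{teo}

\section{Regularity for the autonomous problem}\label{auto}

Throughout this section $F$ does not depend on $x$.

\subsection{A change of variables}

For $v\in\R^3$ let $v'=(v^1,v^2)$. For $N\in S^2$ set
\[
\psi=\chi(N)-\chi(-e_3),\qquad h=\psi\cdot e_3,\qquad k=\psi\cdot N,\qquad t=|N+e_3|.
\]
By Lemma \ref{conv}, $|\psi|\le Ct$ and $h\simeq k\simeq t^2$. Define $M_N\colon N^\perp\to\R^2$ and, for $N\ne-e_3$, two vectors $\xi,\sigma\in\R^2$ by
\[
M_Nv=hv'-v^3\psi',\qquad \xi=\frac{N'}{k},\qquad\sigma=\frac{\psi'}{h}.
\]
The plane $N^\perp$ is oriented by $N$. These formulas come from sending a tangent plane of the convex surface $\chi(S^2)$ to infinity, and using the classical projective invariance of statics (see \cite{Iz}). For the area integrand, $\xi=\sigma$ is the stereographic projection of $N$.

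\begin{lema}\label{proj}
Let $N\ne-e_3$.
\begin{enumerate}
\item $|M_N|\le Ct^2$ and $\det M_N\ge ct^4$.
\item If $v\perp N$, then $-v^3=\xi\cdot M_Nv$ and $(\psi\wedge v)^3=\det(\sigma,M_Nv)$.
\item The map $N\mapsto\xi$ is a $C^1$ diffeomorphism of $S^2\setminus\{-e_3\}$ onto $\R^2$. It extends to a bi-Lipschitz map of $S^2$ onto the Riemann sphere.
\item $\sigma=\mathcal A(\xi)$, where $\mathcal A\in C^1(\R^2,\R^2)$, $D\mathcal A$ is symmetric and $cI\le D\mathcal A\le CI$.
\end{enumerate}
\end{lema}

\begin{proof}
If $v\perp N$, then $|v^3|=|v\cdot(N+e_3)|\le t|v|$, so $|M_N|\le Ct^2$. The map $M_N/h$ is the projection onto $e_3^\perp$ along $\psi$, whose determinant on $N^\perp$ is $k/h$. Hence $\det M_N=hk$, and (1) follows. Both singular values of $M_N$ are therefore comparable to $t^2$.

Since $(M_Nv,0)=hv-v^3\psi$, we have $N'\cdot M_Nv=-kv^3$. This is the first identity in (2), and the second is immediate.

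Let a dot denote the derivative along a tangent vector $\dot N$, and let $A$ be the restriction of $F_{ZZ}(N)$ to $N^\perp$. Then $\dot\psi=A\dot N$ and $\dot\sigma=h^{-2}M_NA\dot N$. The vector $n=N/k$ satisfies $n\cdot\psi=1$ and $n\cdot\dot\psi=0$, so $\dot n\cdot\psi=0$. For $v\perp N$ we obtain
\[
\dot\xi\cdot M_Nv=\dot n\cdot(hv-v^3\psi)=\frac hk\,\dot N\cdot v,\qquad\text{that is,}\qquad \dot N=\frac khM_N^T\dot\xi .
\]
So $N\mapsto\xi$ is a local diffeomorphism. It is proper because $|\xi|\simeq1/t$ near $-e_3$, and hence it is a diffeomorphism. Moreover $|\dot\xi|\simeq t^{-2}|\dot N|\simeq(1+|\xi|^2)|\dot N|$, which proves (3). Finally $D\mathcal A=kh^{-3}M_NAM_N^T$, and (4) follows.
\end{proof}

\subsection{$C^1$ regularity}

\begin{teo}\label{frozen}
If $F$ does not depend on $x$, every continuous conformal weak extremal $X$ is of class $C^1$ in $B$.
\end{teo}

\begin{proof}
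By \eqref{lap1} and Theorem \ref{sch}, it suffices to show that $N$ agrees a.e.\ in $\{\nabla X\ne0\}$ with a locally H\"older continuous map in $B$.

Equation \eqref{EL} with $b=\chi(-e_3)$ says that the form $\psi\wedge dX$ is closed. Let $Y\in H^1(B,\R^3)$ be a primitive, and put
\[
y=(Y^2,-Y^1),\qquad u=-X^3,\qquad w=Y^3 .
\]
Then $dy=M_N\,dX$. Since $X$ is conformal, Lemma \ref{proj}(1) shows that $y$ is quasiregular. If $y$ is constant, then $N=-e_3$ a.e.\ in $\{\nabla X\ne0\}$ and we are done. Otherwise $\nabla X\ne0$ and $N\neq-e_3$ a.e., and by Lemma \ref{proj}(2)
\begin{equation}\label{forms}
du=\xi\cdot dy,\qquad dw=\sigma^1dy^2-\sigma^2dy^1 .
\end{equation}

Outside a discrete set $\Sigma$, the map $y$ is locally a quasiconformal change of variables. In the variable $y$, the functions $u,w$ are in $H^1_{loc}$, and \eqref{forms} gives
\[
\nabla u=\xi,\qquad\dv\mathcal A(\nabla u)=0 .
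\]
By Lemma \ref{proj}(4) and difference quotients, $u\in H^2_{loc}$ and $\tr(D\mathcal A(\nabla u)D^2u)=0$. Lemma \ref{bern} yields $|D^2u|^2\le-C\det D^2u$. Hence $\bar\xi=\xi^1-i\xi^2$ is quasiregular as a function of $y$, with a fixed constant. It is therefore quasiregular in $B\setminus\Sigma$.

Let $z_0\in\Sigma$, and write $y=y(z_0)+\zeta^m$ near $z_0$. Around a point with $\zeta\ne0$ small, $u$ is a bounded solution in a $y$-disc of radius $|\zeta|^m/2$. The Caccioppoli inequality for $u$ and the last bound in Theorem \ref{qr} give $|\xi|\le C|\zeta|^{-m}$. Now write $\bar\xi=H\circ\Theta$. By the H\"older continuity of quasiconformal maps, $H$ has polynomial growth at its isolated singularity $\Theta(z_0)$, so it is meromorphic there. Thus $\xi$ is locally H\"older continuous in $B$ as a map into the Riemann sphere. By Lemma \ref{proj}(3), so is $N$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pmain}

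\subsection{A Caccioppoli inequality and compactness}

Fix $x\in\R^3$ and $e\in S^2$. Let $\K_e$ consist of $0$ and the matrices $p\in\K$ with $N(p)=e$. The sets $\K_e$ and $\K_{-e}$ are orthogonal planes, and their sum is the space of matrices with columns in $e^\perp$. For $q=q^++q^-\in\K_e\oplus\K_{-e}$,
\begin{equation}\label{pm}
e\cdot(q_1\wedge q_2)=\tfrac12\big(|q^+|^2-|q^-|^2\big).
\end{equation}
Set
\[
b=\chi(e),\quad\kappa=(\chi(e)-\chi(-e))\cdot e\simeq1,\quad d=\frac{\chi(e)-\chi(-e)}{\kappa},\quad Qv=(e\cdot v)\,d .
\]
Test fields similar to $Q$ are used for varifolds by Allard \cite{All}.

\begin{lema}\label{alg}
\begin{enumerate}
\item For $p\in\K$, $\langle a_b(p),Qp\rangle\ge c\dist(p,\K_e\cup\K_{-e})^2$.
\item For $p\in\K_e\cup\K_{-e}$ and $q\in\K_e\oplus\K_{-e}$, $\langle a_b(p),q\rangle=\kappa\langle p^-,q^-\rangle$.
\item There is a $3\times3$ matrix $M$ with $|M|\le C$ such that, for $p\in\K$, $P\in\K_e$ and $q=p-P$,
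\[
\langle a_b(p),Mq\rangle+e\cdot(q_1\wedge q_2)\ge\tfrac14|q|^2,\qquad|a_b(p)|\le C|q|.
\]
\end{enumerate}
\end{lema}

\begin{proof}
(1) Let $Z=p_1\wedge p_2=|Z|N$ and $\chi=\chi(N)$. We have
\[
Qp_1\wedge p_2+p_1\wedge Qp_2=d\wedge(Z\wedge e)=Z-(d\cdot Z)e.
\]
By Lemma \ref{conv}, $s=(\chi(e)-\chi)\cdot e/\kappa$ lies in $[0,1]$. Hence \eqref{pair} and Lemma \ref{conv} give
\[
\langle a_b(p),Qp\rangle=Z\cdot\big[(1-s)(\chi-\chi(e))+s(\chi-\chi(-e))\big]\ge c|p|^2\min_\pm|N\mp e|^2 .
\]
Rotating $N$ to $\pm e$ shows that $\dist(p,\K_{\pm e})\le|p||N\mp e|$.

(2) Both sides vanish if $p\in\K_e$. For $p\in\K_{-e}$ use \eqref{pair} and the polarization of \eqref{pm}.

(3) The second bound follows from $a_b(P)=0$ and \eqref{lip}. Let
\[
G(p)=\kappa^{-1}\langle a_b(p),q\rangle+e\cdot(q_1\wedge q_2).
\]
By (2) and \eqref{pm}, $G(p)=\frac12|q|^2$ when $p\in\K_e\cup\K_{-e}$. In general let $\delta\le|q|$ be the distance from $p$ to this set. Comparing with a nearest point and using \eqref{lip},
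\[
G(p)\ge\tfrac12|q|^2-C\delta|q|\ge\tfrac14|q|^2-C\delta^2.
\]
Since $Qq=Qp$, by (1) we may take $M=\kappa^{-1}I+\Lambda Q$ with $\Lambda$ large.
\end{proof}

From now on $X$ is as in Theorem \ref{main}. We fix a disc $B'\subset\subset B$, and consider only $z\in B'$ and $r\le r_0$, where $r_0$ is small. Constants are uniform in $z$ and $r$.

\begin{lema}\label{cacc}
Let $\ell$ be affine with $\nabla\ell\in\K$, and let $\eta\in C_0^\infty(B_r(z))$, $\eta\ge0$. Then
\[
\int\eta^2|\nabla(X-\ell)|^2\le C\int|\nabla\eta|^2|X-\ell|^2+C\int\eta^2\big(|X-X(z)|^2+|X-\ell|\big)|\nabla X|^2 .
\]
\end{lema}

\begin{proof}
Take $x=X(z)$ and $e$ with $\nabla\ell\in\K_e$. Put $W=X-\ell$ and test \eqref{EL} with $\eta^2MW$. By \eqref{lip}, replacing $a_b(X,\nabla X)$ by $a_b(x,\nabla X)$ produces an error of at most $C|X-x||\nabla X|$. An integration by parts gives
\[
\Big|\int\eta^2e\cdot(\partial_1W\wedge\partial_2W)\Big|\le C\int\eta|\nabla\eta||W||\nabla W|.
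\]
Hence, by Lemma \ref{alg}(3), $\int\eta^2|\nabla W|^2$ is at most
\[
C\int\Big[\eta|\nabla\eta||W||\nabla W|+\eta|X-x||\nabla X|\big(\eta|\nabla W|+|\nabla\eta||W|\big)+\eta^2|W||\nabla X|^2\Big].
\]
Young's inequality concludes the proof.
\end{proof}

Take for $\ell$ the mean value of $X$ in $B_r(z)$. Since $X$ is continuous, the last term in Lemma \ref{cacc} can be absorbed if $r_0$ is small. The Sobolev--Poincar\'e inequality and the Gehring lemma, applied in a disc slightly larger than $B'$, give $s_0>2$ such that
\begin{equation}\label{geh}
\Big(\fint_{B_{r/2}(z)}|\nabla X|^{s_0}\Big)^{2/s_0}\le CD(z,r),\qquad D(z,r):=\fint_{B_r(z)}|\nabla X|^2 .
\end{equation}

When $D(z,r)>0$ we define the \emph{rescaling} of $X$ at $(z,r)$ by
\[
V(y)=\frac{X(z+ry)-X(z)}{\ep},\qquad\ep=rD(z,r)^{1/2}.
\]
Then $\fint_B|\nabla V|^2=1$. By \eqref{geh} the rescalings are bounded in $W^{1,s_0}(B_{1/2})$, hence precompact in $C(\overline B_{1/2})$. From \eqref{EL}, \eqref{lip} and Lemma \ref{cacc} we get, for $\varphi$ and $\eta$ supported in $B_{1/2}$ and $\nabla\ell\in\K$,
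\begin{gather}
\Big|\int\langle a_b(X(z),\nabla V),\nabla\varphi\rangle\Big|\le C\ep\big(\|\nabla\varphi\|_{L^2}+\|\varphi\|_{L^\infty}\big),\label{ELV}\\
\int\eta^2|\nabla(V-\ell)|^2\le C\int|\nabla\eta|^2|V-\ell|^2+C\ep\|\eta\|^2_{L^\infty}\Big(\ep+\sup_{B_{1/2}}|V-\ell|\Big).\label{caccV}
\end{gather}

The next proof uses the weak continuity of minors, as in the theory of elliptic differential inclusions \cite{Sv,LT}.

\begin{lema}\label{comp}
Let $V_k$ be rescalings at $(z_k,r_k)$ with $\ep_k\to0$. Then a subsequence converges strongly in $H^1(B_{1/2})$ to a conformal map $V\in C^1(B_{1/2})$.
\end{lema}

\begin{proof}
We may assume that $X(z_k)\to x$, that $V_k\to V$ uniformly and weakly in $W^{1,s_0}(B_{1/2})$, and that $\nabla V_k$ generates a Young measure $(\nu_y)$, supported in $\K$. Below, $a_b$ and $\chi$ are evaluated at $x$.

Use \eqref{ELV} with $\varphi=\phi M(V_k-V)$, where $\phi\in C_0^\infty(B_{1/2})$ and $M$ is any constant matrix. Since $|\nabla V_k|^2$ is equi-integrable, for a.e.\ $y$ the measure $\nu=\nu_y$ and its barycenter $\bar p=\nabla V(y)$ satisfy
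\begin{equation}\label{young}
\int\langle a_b(p),M(p-\bar p)\rangle\,d\nu(p)=0\qquad\text{for all }b\text{ and }M .
\end{equation}
The function
\[
e\mapsto(\chi(e)-\chi(-e))\cdot\int\big(\chi(N(p))-\chi(e)\big)\wedge p_1\,d\nu(p)
\]
is continuous on $S^2$. It is odd, because it does not change if $\chi(e)$ is replaced by $\chi(-e)$ under the integral. So it vanishes at some $e\perp\bar p_1$. With $b,d,Q$ associated to this $e$,
\[
\int\langle a_b(p),Q\bar p\rangle\,d\nu=\sum_{j=1}^2(e\cdot\bar p_j)\;d\cdot\!\int a_b(p)_j\,d\nu=0 .
\]
By \eqref{young} with $M=Q$ and Lemma \ref{alg}(1), $\nu$ is supported in $\K_e\cup\K_{-e}$. Then \eqref{young} with $M=I$ and Lemma \ref{alg}(2) give $\int|p^--\bar p^-|^2d\nu=0$. Exchanging $e$ and $-e$, we get the same for $p^+$.

Hence $\nu$ is a Dirac mass and the convergence is strong. By \eqref{ELV}, $V$ is a continuous conformal weak extremal for $F(x,\cdot)$, and Theorem \ref{frozen} applies.
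\end{proof}

\subsection{H\"older continuity of the gradient}

We combine the blow-up method \cite{Ev} with an alternative between nondegenerate and degenerate scales, as in \cite{DuM}. Set
\[
E(z,r)=\min_{P\in\K}\fint_{B_r(z)}|\nabla X-P|^2,\qquad U(z,r)=E(z,r)+rD(z,r)^{3/2}.
\]

\begin{lema}\label{nondeg}
There are $\delta,\alpha>0$ such that $U(z,r)\le\delta D(z,r)$ implies
\[
E(z,\rho)\le C(\rho/r)^{2\alpha}D(z,r)\qquad\text{for }0<\rho\le r.
\]
\end{lema}

\begin{proof}
We first claim that there is $C_0$ with the following property: for each $\theta\in(0,1/8)$ there is $\delta>0$ such that
\begin{equation}\label{decay}
U(z,r)\le\delta D(z,r)\quad\Longrightarrow\quad E(z,\theta r)\le C_0\theta^2U(z,r).
\end{equation}
Suppose this fails for some $C_0$ and $\theta$. Then the conclusion fails along a sequence $(z_k,r_k)$ with $\tau_k^2:=U(z_k,r_k)/D(z_k,r_k)\to0$. The rescalings satisfy $\ep_k\le\tau_k^2$. There are affine maps $\ell_k$ with $P_k=\nabla\ell_k\in\K$ such that $W_k=(V_k-\ell_k)/\tau_k$ has mean zero and $\fint_B|\nabla W_k|^2\le1$. Along a subsequence, $X(z_k)\to x$, $W_k\rightharpoonup W$ in $H^1(B)$ and $P_k\to P_*$ with $|P_*|=1$. We choose the axes so that $P_*=(e_1,e_2)/\sqrt2$.

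The cone $\K$ is the zero set of the quadratic map $p\mapsto(p_1-ip_2)\cdot(p_1-ip_2)$, and it is a smooth manifold near $P_*$. Expanding this map at $P_k$, we see that $\nabla W$ takes values in the tangent space of $\K$ at $P_*$. This means that $W^1+iW^2$ is holomorphic.

Next,
\[
\frac{a_0(X(z_k),\nabla V_k)-a_0(X(z_k),P_k)}{\tau_k}-D_pa_0(x,P_*)\nabla W_k\to0\quad\text{in }L^1(B).
\]
On the set $\{|\nabla W_k|\le\tau_k^{-1/2}\}$ this follows from the continuity of $D_pa_0$. On its complement, whose measure is at most $C\tau_k$, it follows from \eqref{lip}. Now divide \eqref{ELV} by $\tau_k$, take $\varphi=\phi e_3$ and let $k\to\infty$. When \eqref{pair} is differentiated in $p$, the term containing $\chi$ undifferentiated is a null Lagrangian. What remains is
\[
\sum_{i,j=1}^2F_{Z^iZ^j}(x,e_3)\,\partial_i\partial_jW^3=0\quad\text{in }B_{1/2}.
\]
Therefore $|\nabla^2W|\le C$ in $B_{1/4}$.

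Choose $\tilde P_k\in\K$ with $(\tilde P_k-P_k)/\tau_k\to\nabla W(0)$, and put $\tilde\ell_k(y)=\ell_k(0)+\tau_kW(0)+\tilde P_ky$. Then $(V_k-\tilde\ell_k)/\tau_k\to W-W(0)-\nabla W(0)y$ in $L^2$. Also $V_k-\tilde\ell_k\to0$ uniformly in $B_{1/2}$, by precompactness. So the last term in \eqref{caccV} is $o(\tau_k^2)$, and a cut-off function supported in $B_{2\theta}$ gives
\[
\limsup_{k\to\infty}\frac{E(z_k,\theta r_k)}{U(z_k,r_k)}\le\frac{C}{\theta^2}\fint_{B_{2\theta}}|W-W(0)-\nabla W(0)y|^2\le C_1\theta^2,
\]
with $C_1$ independent of $\theta$ and $C_0$. This proves \eqref{decay} with $C_0=2C_1$.

Fix $\theta$ with $C_0\theta^2+2\theta\le1/4$. Since
\[
|D(z,\theta r)^{1/2}-D(z,r)^{1/2}|\le(1+\theta^{-1})E(z,r)^{1/2},
\]
we can decrease $\delta$ so that the hypothesis in \eqref{decay} gives $\frac12D(z,r)\le D(z,\theta r)\le\frac32D(z,r)$. Then $U(z,\theta r)\le\frac14U(z,r)$, and the hypothesis holds again at the radius $\theta r$. The lemma follows by iteration.
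\end{proof}

\begin{lema}\label{deg}
There is $\theta_*>0$ with the following property. If $rD(z,r)^{1/2}\le\theta_*$, then for some $\rho\in[\theta_*r,r/2]$
\begin{equation}\label{alt}
U(z,\rho)\le\delta D(z,\rho)\qquad\text{or}\qquad D(z,\rho)\le\tfrac12D(z,r).
\end{equation}
\end{lema}

\begin{proof}
Otherwise take counterexamples $(z_k,r_k)$ for $\theta_*=1/k$, and let $V$ be given by Lemma \ref{comp}. If $\nabla V(0)=0$, then $\fint_{B_s}|\nabla V|^2<1/2$ for some $s<1/2$. If $\nabla V(0)\neq0$, then $\fint_{B_s}|\nabla V-\nabla V(0)|^2<\delta\fint_{B_s}|\nabla V|^2$ for some $s<1/2$. Since the convergence is strong and $\ep_k\to0$, \eqref{alt} holds with $\rho=sr_k$ for large $k$. This is a contradiction.
\end{proof}

\begin{teo}\label{c1}
$\nabla X$ is locally H\"older continuous in $B$.
\end{teo}

\begin{proof}
Decrease $r_0$ so that $rD(z,r)^{1/2}\le\theta_*$ for all $z\in B'$ and $r\le r_0$. Fix $z$ and apply Lemma \ref{deg} repeatedly, starting from $r_0$ and stopping when the first alternative occurs. We obtain radii $r_j$ with $\theta_*r_j\le r_{j+1}\le r_j/2$ and $D(z,r_j)\le C2^{-j}$. Hence $E(z,\rho)\le D(z,\rho)\le C\rho^{2\beta}$, for some $\beta>0$, down to the stopping radius, or for all $\rho$ if the process never stops. Below the stopping radius we use Lemma \ref{nondeg}. In all cases $E(z,\rho)\le C\rho^{2\min\{\alpha,\beta\}}$, and Campanato's criterion applies.
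\end{proof}

\subsection{$H^2$ regularity}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
We may assume that $X$ is not constant. We work in a disc $B'\subset\subset B$ on which $X$ is not constant. By Theorem \ref{c1}, $\nabla X$ is bounded in $B'$ and $\Omega=\{z\in B'\colon\nabla X(z)\ne0\}$ is open.

\medskip

\emph{Step 1: the curvature inequality in $\Omega$.} Near a point of $\Omega$, after a rotation, $X$ is an orientation preserving $C^1$ reparametrization of the graph of a $C^{1,\alpha}$ function $u$. Vertical variations show that
\begin{equation}\label{graph}
\dv g_\xi(y,u,\nabla u)=g_u(y,u,\nabla u),\qquad g(y,u,\xi)=F\big((y,u),(-\xi,1)\big).
\end{equation}
By difference quotients $u\in H^2_{loc}$. Hence $N\in H^1_{loc}(\Omega)$, and $X\in H^2_{loc}(\Omega)$ by \eqref{lap2}.

Write $\partial_jN=S\partial_jX$, where $S$ is a symmetric map of $N^\perp$, and let $A$ be the restriction of $F_{ZZ}(X,N)$ to $N^\perp$. Then $\partial_j[\chi(X,N)]=AS\partial_jX+O(|\nabla X|)$, and \eqref{EL} takes the nondivergence form
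\[
\tr(AS)\,\partial_1X\wedge\partial_2X=O(|\nabla X|^2).
\]
So $|\tr(AS)|\le C$, and Lemma \ref{bern} gives $-\det S\ge c|S|^2-C$. Multiplying by $|\partial_1X|^2$,
\begin{equation}\label{key}
-N\cdot(\partial_1N\wedge\partial_2N)\ge c|\nabla N|^2-C\qquad\text{a.e.\ in }\Omega .
\end{equation}

\medskip

\emph{Step 2: the $H^2$ bound.} Let $\mu=\log|\partial_1X|$ and $f_j=e^{-\mu}\partial_jX$. In $\Omega$ we have $f_2\cdot\partial_2f_1=\partial_1\mu$ and $f_2\cdot\partial_1f_1=-\partial_2\mu$. This gives, in the sense of distributions in $\Omega$, the Gauss equation
\[
\Delta\mu=\partial_1f_2\cdot\partial_2f_1-\partial_2f_2\cdot\partial_1f_1=-N\cdot(\partial_1N\wedge\partial_2N).
\]
By \eqref{key}, the function $v=\mu+C|z|^2$ satisfies $\Delta v\ge c|\nabla N|^2$ in $\Omega$ (compare \cite{BR}). It is continuous from $B'$ to $[-\infty,\infty)$, and equals $-\infty$ exactly on $B'\setminus\Omega$. At those points the mean value inequality is trivial, so $v$ is subharmonic in all of $B'$.

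It follows that $\Delta v$ is a locally finite measure in $B'$. Thus $|\nabla N|^2$ is integrable on $\Omega\cap K$ for every compact $K\subset B'$. Moreover the relatively closed set $B'\setminus\Omega$ is polar, so it has zero length. Therefore $N\in H^1_{loc}(B')$. By \eqref{lap2}, $\Delta X\in L^2_{loc}(B')$, and $X\in H^2_{loc}(B')$.

\medskip

\emph{Step 3: continuity of the normal.} This step is close to \cite{Si}. Let $\phi(r)=\int_{B_r(z)}|\nabla N|^2$, and let $H$ be the harmonic extension of $N|_{\partial B_r(z)}$. Then $|H|\le1$ and, for a.e.\ $r$,
\[
\int_{B_r(z)}|\nabla H|^2\le\min\{\phi(r),r\phi'(r)\}.
\]
Integrating \eqref{key} and applying Theorem \ref{wente} to $N$ and $H$,
\[
\phi(r)\le C\phi(r)^{3/2}+Cr\phi'(r)+Cr^2 .
\]
For small $r$, locally uniformly in $z$, the first term on the right can be absorbed. Hence $\phi(r)\le Cr^{2\beta}$ for some $\beta>0$, and (2) follows from Morrey's criterion.

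\medskip

\emph{Step 4: the expansion.} Let $z_0\in B'$. We normalize $z_0=0$, $X(0)=0$ and $N(0)=e_3$, and put
\[
\Xi=X^1+iX^2,\qquad\gamma=\frac{N^1-iN^2}{1+N^3}.
\]
Conformality means that $N\wedge X_z=iX_z$. Near $0$ this is equivalent to
\[
X_z=\tfrac12\,\Xi_z\,\big(1-\gamma^2,\,-i(1+\gamma^2),\,-2\gamma\big).
\]
In particular $\Xi_{\bar z}=-\overline{\gamma^2\,\Xi_z}$, and $\Xi$ is not constant near $0$. Since $\gamma$ is H\"older continuous and $\gamma(0)=0$, Lemma \ref{hw} gives $a\neq0$ and $m\ge1$ with
\begin{equation}\label{exp}
\Xi=az^m+o(|z|^m),\qquad D\Xi=D(az^m)+o(|z|^{m-1}).
\end{equation}
This proves (1).

\medskip

\emph{Step 5: higher integrability.} In nondivergence form, \eqref{graph} has continuous coefficients and a bounded right hand side. Thus $u\in W^{2,s}_{loc}$ and $\nabla N\in L^s_{loc}(\Omega)$ for all $s<\infty$.

Let $0$ be a branch point, so that $m\ge2$. By \eqref{exp}, for small $r$ the annulus $\{r<|z|<2r\}$ is covered by a bounded number of pieces which are graphs over discs of radius comparable to $r^m$. Each graph extends to the double of its disc, its gradient is bounded, and the oscillation of the coefficients on it tends to $0$ with $r$. The scaled $W^{2,s}$ estimate bounds the $L^s$ mean of $D^2u$ by $Cr^{-m}$. So the $L^s$ mean of $\nabla N$ on the annulus is at most $C/r$, while $|\nabla X|\le Cr$ there. By \eqref{lap2}, $\Delta X\in L^s$ near $0$. Hence $X\in W^{2,s}_{loc}$, and $X\in C^{1,\alpha}_{loc}$ for all $\alpha<1$.
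\end{proof}

\section{The minimizing case}\label{minim}

In this section $F$ is of class $C^3$ for $Z\ne0$ and $X$ is a solution of \eqref{problem}. Recall that $X$ is continuous in $\overline B$. With Theorem \ref{main} available, we adapt the ideas of \cite{O,G,Alt,GOR}.

\begin{lema}\label{inj}
$X$ is injective on $\partial B$.
\end{lema}

\begin{proof}
Otherwise $X$ is constant on an arc of $\partial B$. Attach a lune to $B$ along this arc, and extend $X$ by the same constant. Composing with a Riemann map of the enlarged Jordan domain, we get a solution of \eqref{problem} which is constant on an open set. This contradicts Theorem \ref{main}(1).
\end{proof}

By an \emph{extremal surface} we mean an oriented embedded $C^2$ surface on which the first variation of $\F$ vanishes.

\begin{lema}\label{true}
Every $z_0\in B$ has a neighborhood which $X$ maps, openly and preserving the orientation, into an extremal surface.
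\end{lema}

\begin{proof}
By Schauder theory, $C^{1,\alpha}$ weak solutions of \eqref{graph} are $C^{2,\alpha}$. So we may assume that $z_0$ is a branch point. We normalize as in Step 4 above, with $m\ge2$.

Choose a linear map $T$ of the plane with $\det T=1$ such that
\[
g(y,u,\xi)=F\big((T^{-1}y,u),(-T^T\xi,1)\big)
\]
has $g_{\xi\xi}(0,0,0)$ equal to a multiple of $I$. Multiplying $F$ by a constant, we assume it is $I$. By Theorem \ref{qr} and \eqref{exp}, $y=T\Xi$ equals $\zeta^m$ for a quasiconformal coordinate $\zeta$. This coordinate is $C^1$ for $z\ne0$. It is bi-Lipschitz, since $|\zeta|\simeq|z|$ and both singular values of $Dy$ are comparable to $|z|^{m-1}$.

Write $X^3=u(\zeta)$. Away from $0$, $u$ is locally a function of $y$ and solves the Euler equation of $g$. Its gradient in $y$ is a smooth function of $N$. So this gradient is H\"older continuous in $\zeta$ and vanishes at $0$.

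Let $\omega=e^{2\pi i/m}$ and $h(\zeta)=u(\omega\zeta)-u(\zeta)$. Subtracting the equations of the two sheets, we obtain in the variable $y$
\begin{equation}\label{lin}
\dv(A\nabla h+bh)=b\cdot\nabla h+ch,
\end{equation}
where $A,b,c$ are averages of $g_{\xi\xi},g_{\xi u},g_{uu}$. They are H\"older continuous in $\zeta$, and $A(0)=I$. In the variable $\zeta$ the equation keeps its form, with coefficients $O^TAO$, $(D_\zeta y)^Tb$ and $c\det D_\zeta y$. Here $O$ is the rotation by $(m-1)\arg\zeta$. These coefficients are still H\"older continuous, because $A-I$ vanishes at $0$. The equation holds across $0$, since $h$ is Lipschitz.

Suppose that $h$ does not vanish identically near $0$. By Lemma \ref{nodal} and the implicit function theorem there is a $C^1$ function $\vartheta(r)$, defined for small $r>0$, such that $|r\vartheta'(r)|\le C$, and $h=0$, $\nabla h\ne0$ at $re^{i\vartheta(r)}$. Let $\beta$ be the piecewise linear homeomorphism of $[0,2\pi]$, affine on each half, with $\beta(0)=0$ and $\beta(\pi)=2\pi/m$. Reparametrize the surface by
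\[
re^{i\phi}\mapsto\zeta=re^{i(\vartheta(r)+\beta(\phi))},
\]
which is bi-Lipschitz and preserves the orientation. After a dilation we obtain a Lipschitz map $V$ on $B_3$ with $V(s,0)=V(-s,0)$. It is a $C^1$ immersion on the closed upper half disc minus the origin. Its normals $N^\pm$ at $(\pm\frac12,0)$ are different, because $\nabla h\neq0$.

Replace $V$ by the map $V^*$ of Lemma \ref{cut}. This gives another minimizer in $\mathcal C(\Gamma)$, not necessarily conformal. Near $(0,\frac12)$, $V^*$ is a $C^1$ immersion on each side of $\{s=0\}$, so it satisfies \eqref{EL} there. The right hand side is bounded, so the normal component $\partial_2V^*\wedge\chi$ of the flux does not jump across $\{s=0\}$. Thus $\chi(N^+)-\chi(N^-)$ is parallel to $\partial_2V^*(0,\frac12)$, which is orthogonal to $N^+$. Lemma \ref{conv} gives $N^+=N^-$, a contradiction.

Hence $h\equiv0$ near $0$, and $u$ is a single valued function of $y$. Its gradient is H\"older continuous, so it is a weak solution also across $y=0$. Its graph is the required surface.
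\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{imm}}]
It suffices to show that there are no branch points. The stated regularity then follows from Schauder theory applied to \eqref{graph} and \eqref{lap2}.

Consider the set of germs of extremal surfaces at their points. We give it the topology in which the germs of any one surface form an open copy of that surface. It is a Hausdorff space. Indeed, suppose two surfaces agree on open sets accumulating at a common point. Near that point they are graphs whose difference solves \eqref{lin}, and Lemma \ref{nodal}, after a linear change of variables, shows that their germs coincide. The induced metric and the orientation give this space a complex structure.

By Lemma \ref{true}, each $z\in B$ determines a germ $\pi(z)$. The map $\pi$ is holomorphic from $B$ onto a Riemann surface $R$, and $X=\iota\circ\pi$, where $\iota\colon R\to\R^3$ is a conformal immersion. We have to show that $\pi$ has no critical points.

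Let $J$ be the set of points $w\in\partial B$ for which there is a sequence $z_n\to w$ in $B$ such that $\pi(z_n)$ converges in $R$. Given such a sequence, take a closed disc $\Delta\subset R$ around the limit, on which $\iota$ is injective. Since $X(w)\notin\iota(\partial\Delta)$, the connected set $\pi(B\cap B_r(w))$ lies in $\Delta$ for small $r$. There $\pi=(\iota|_\Delta)^{-1}\circ X$. It follows that $J$ is open in $\partial B$, and that $\pi$ extends to a continuous proper map $B\cup J\to R$. By Lemma \ref{inj} it is injective on $J$.

Let $\hat R$, which is $B$, $\C$ or the sphere, be the universal cover of $R$. Let $\hat\pi\colon B\cup J\to\hat R$ be a lift of $\pi$, and write $X=\hat\iota\circ\hat\pi$. The lift is also proper, and injective on $J$. There are three cases.

\medskip

\emph{Case 1: $J=\emptyset$.} There is no proper holomorphic map from $B$ to $\C$ or to the sphere. So $\hat R=B$ and $\hat\pi$ is a finite Blaschke product. If its degree were at least two, there would be sequences $z_n,\tilde z_n$ with $\hat\pi(z_n)=\hat\pi(\tilde z_n)$ tending to different points of $\partial B$. This contradicts Lemma \ref{inj}. So $\hat\pi$ is injective.

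\medskip

\emph{Case 2: $J\ne\emptyset$ and $\partial B\setminus J$ has at least two points.} We show that this cannot occur. Let $\{e^{it}\colon t_1<t<t_2\}$ be a component of $J$, so that $t_2-t_1<2\pi$. The path $t\mapsto\pi(e^{it})$ is injective and lies in $R=\pi(B)$. Since $\pi$ is locally a power map, the path has local lifts to $B$. Let $\gamma\colon(t_-,t_+)\to B$ be a maximal one.

Suppose that $\gamma(t)$ has a cluster point $z\in B$ as $t\to t_+$. By properness $e^{it_+}\in J$. Since $z$ is isolated in its fiber, $\gamma(t)\to z$, and the lift can be continued. This contradicts maximality. Hence $|\gamma(t)|\to1$. Since $X(\gamma(t))=X(e^{it})$, Lemma \ref{inj} gives $\gamma(t)\to e^{it_+}$. The same holds at $t_-$.

So $\gamma$ is a crosscut of $B$. Together with the arc $\{e^{it}\colon t_+\le t\le t_-+2\pi\}$ it bounds a Jordan domain $B''$, and $X$ maps $\partial B''$ homeomorphically onto $\Gamma$ with the right orientation. Composing $X$ with a Riemann map of $B''$, we get an element of $\mathcal C(\Gamma)$ with smaller energy, which is absurd.

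\medskip

\emph{Case 3: $\partial B\setminus J$ has at most one point.} Then $\hat\Gamma=\hat\pi(J)$ is a Jordan curve, or a properly embedded line and $\hat R$ is not compact. It divides $\hat R$ into a left component $H_+$ and a right component $H_-$. The proper map $\hat\pi$ has constant degrees $d_\pm\ge0$ over them, and $d_+=d_-+1$ by the argument principle. In particular $H_+\subset\hat\pi(B)$. The domain $H_+$ is simply connected: when $\hat\Gamma$ is a Jordan curve, this is because $\hat\pi(\overline B)$ is compact.

Let $\Psi\colon B\to H_+$ be a Riemann map. By Carath\'eodory's theorem it extends to a homeomorphism from $B\cup J'$ onto $H_+\cup\hat\Gamma$. Here $J'=\partial B$ if $J=\partial B$, and $J'$ is an open arc if $J=\partial B\setminus\{w\}$. In the second case, $\Psi(z)$ leaves every compact subset of $\hat R$ as $z\to\partial B\setminus J'$. Then its preimages under $\hat\pi$ tend to $w$, so $\hat\iota(\Psi(z))\to X(w)$.

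In both cases $\hat\iota\circ\Psi$ is continuous in $\overline B$ and parametrizes $\Gamma$ monotonically, with the right orientation. It is conformal, and by a change of variables
\[
d_+\,\F(\hat\iota\circ\Psi)\le\F(X).
\]
So it belongs to $\mathcal C(\Gamma)$, and minimality forces $d_+=1$ and $d_-=0$. The open set $\hat\pi(B)$ then misses $H_-$, and hence also $\hat\Gamma$. Therefore $\hat\pi$ is injective in $B$.

\medskip

In the cases that occur, $\hat\pi$ is injective in $B$. So $\pi$ has no critical points.
\end{proof}

\section{Comments}\label{comm}

The continuity assumed in Theorem \ref{main} is automatic when $F$ does not depend on $x$. In that case the last term in Lemma \ref{cacc} is absent, so \eqref{geh} holds for every conformal weak extremal in $H^1$.

The results apply to the Holmes--Thompson area of any smooth, strongly convex Finsler metric on $\R^3$ which is comparable to the Euclidean one. By Cauchy's projection formula, its integrand is $\int_{S^2}|Z\cdot v|\,\rho(x,v)\,dv$ with $\rho$ smooth and positive. Such an integrand is smooth for $Z\ne0$ and satisfies (F2).

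We do not treat differentiability up to $\partial B$, nor surfaces in $\R^n$ with $n\ge4$. Lemmas \ref{proj} and \ref{alg} depend on the codimension being one.

\appendix

\section{Results on linear elliptic equations in two variables}\label{appA}

The first lemma is the pointwise inequality behind \cite[Lemma A.1]{DM}.

\begin{lema}\label{bern}
Let $A,S$ be symmetric $2\times2$ matrices with $0<\lambda I\le A\le\Lambda I$. Then
\[
-\det S\ge\frac{\lambda}{4\Lambda}|S|^2-\frac{1}{2\lambda^2}\big(\tr(AS)\big)^2 .
\]
\end{lema}

\begin{proof}
By the Cayley--Hamilton theorem and Young's inequality,
\[
-\tr A\,\det S=\tr(AS^2)-\tr S\,\tr(AS)\ge\frac\lambda2|S|^2-\frac1\lambda\big(\tr(AS)\big)^2 .
\]
Now divide by $\tr A\in[2\lambda,2\Lambda]$.
\end{proof}

The next two lemmas are versions of the theorem of Hartman and Wintner \cite{HW}.

\begin{lema}\label{hw}
Let $f\in H^1$ solve $f_{\bar z}=L(z)f_z$ near $0$, where $L(z)$ is real linear, $L\in C^\alpha$ with $0<\alpha<1$, and $L(0)=0$. If $f(0)=0$ and $f$ does not vanish identically near $0$, then there are $a\ne0$ and $m\ge1$ such that
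\[
f=az^m+o(|z|^m),\qquad Df=D(az^m)+o(|z|^{m-1}).
\]
\end{lema}

\begin{proof}
Since $\Delta f=4\partial_z(Lf_z)$, Theorem \ref{sch} applies uniformly to $f(r\,\cdot)$ for small $r$. In particular $f\in C^1$. The map $f$ is quasiregular near $0$, so by Theorem \ref{qr}
\[
s_*=\sup\{s\colon f=O(|z|^s)\}\in[1,\infty).
\]
Take $s\in(s_*-\alpha,s_*)$ such that $s+\alpha$ is not an integer, and let $n=\lceil s+\alpha\rceil$. By Theorem \ref{sch}, $Df=O(|z|^{s-1})$, so $f_{\bar z}=O(|z|^{s+\alpha-1})$.

Let $G$ be $z^n$ times the Cauchy transform, over a small disc, of $z^{-n}f_{\bar z}$. This last function is $O(|z|^{s+\alpha-n-1})$, with an exponent in $(-2,-1)$. Hence $G=O(|z|^{s+\alpha})$. The function $f-G$ is holomorphic, and it is not $O(|z|^{s+\alpha})$. So it has a leading term $az^m$ with $1\le m<s+\alpha$. Thus $r^{-m}f(r\,\cdot)\to az^m$ locally uniformly, and by Theorem \ref{sch} also in $C^1$.
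\end{proof}

\begin{lema}\label{nodal}
Let $h$ be a Lipschitz weak solution of \eqref{lin} near $0$, with $h(0)=0$. Assume that $A,b,c$ are H\"older continuous, $A$ is symmetric and $A(0)=I$. Then either $h\equiv0$ near $0$, or $h\in C^1$ and there are $a\ne0$ and $l\ge1$ such that
\[
h=\operatorname{Re}(az^l)+o(|z|^l),\qquad\nabla h=\nabla\operatorname{Re}(az^l)+o(|z|^{l-1}).
\]
\end{lema}

\begin{proof}
In a small disc, the solution of \eqref{lin} with boundary value $1$ exists, is $C^{1,\alpha}$ and is uniformly close to $1$. Let $h_0$ be the multiple of it with $h_0(0)=1$. Then $v=h/h_0$ solves $\dv(\tilde A\nabla v)=0$, where $\tilde A=h_0^2A$.

Let $v^*$ be the function with $v^*(0)=0$ whose gradient is $\tilde A\nabla v$ rotated by $\pi/2$. Identifying $\R^2$ with $\C$, the map $f=v+iv^*$ satisfies
\[
f_{\bar z}=(I-\tilde A)(I+\tilde A)^{-1}\overline{f_z}.
\]
Now apply Lemma \ref{hw}.
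\end{proof}

\section{A Lipschitz cut and paste}\label{appB}

The following construction is due to Osserman \cite{O}. Points of the plane are written $(s,t)$.

\begin{lema}\label{cut}
Let $V\colon B_3\to\R^3$ be Lipschitz, with $V(s,0)=V(-s,0)$ for $|s|\le1$. There is a Lipschitz map $V^*\colon B_3\to\R^3$ such that
\begin{enumerate}
\item $V^*=V$ outside $[-2,2]^2$, and $V$ and $V^*$ have the same energy $\F$ in $B_3$;
\item near $(0,\frac12)$, $V^*(s,t)=V(s+1-t,s)$ for $s\ge0$, and $V^*(s,t)=V(s-1+t,-s)$ for $s\le0$.
\end{enumerate}
\end{lema}

\begin{proof}
Let $\eta(t)=\min\{1,(2-|t|)_+\}$. On the set $\{|s|+|t|>1\}$ define
\begin{align*}
\Lambda_1(s,t)&=\big(s,\;t-\sgn(t)\,(1-|s|)_+\,\eta(t)\big),\\
\Lambda_2(s,t)&=\big(s-\sgn(s)\,(1-|t|)_+\,\eta(s),\;t\big).
\end{align*}
These are orientation preserving homeomorphisms onto the complements of $[-1,1]\times\{0\}$ and $\{0\}\times[-1,1]$, respectively. They are locally bi-Lipschitz with uniform constants, and they are the identity outside $[-2,2]^2$.

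Put $V^*=V\circ\Lambda_1\circ\Lambda_2^{-1}$. At a point $(0,t)$ with $|t|\le1$, its limits from the two sides are $V(\pm(1-|t|),0)$, which agree. So $V^*$ extends continuously to $B_3$, and it is Lipschitz. Property (1) follows by a change of variables, and (2) by direct substitution.
\end{proof}

\end{document}
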